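\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\newcommand{\Hm}{{\mathcal H}}
\newcommand{\Ls}{{\mathcal L}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{Hthm}{Hodge Theorem}

\begin{document}
\title[Hodge decomposition for K\"ahler currents]
{Hodge decomposition for K\"ahler currents on singular varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hodge theorem for singular K\"ahler metrics under a condition on the size of the potential. Let a K\"ahler current on a compact K\"ahler space with arbitrary singularities be smooth on a Zariski open set. If its potential is bounded by a power of $\log|\log\operatorname{dist}|$, then its $L^2$ harmonic forms represent the intersection cohomology and have the Hodge and Lefschetz decompositions. On manifolds of dimension at most three we find the exact condition: the theorem holds iff the current has full Monge-Amp\`ere mass.
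\end{abstract}

\maketitle

\section{Introduction.}\label{Introduction}

This article extends the following classical statement to singular K\"ahler metrics on singular varieties.

\begin{Hthm}
Let $(V,\omega)$ be a compact K\"ahler manifold of dimension $n$, let $\Hm^k$ be the space of harmonic $k$-forms, and let $H$ be the orthogonal projection onto it. Then
\begin{itemize}
\item[(i)] every closed form $\xi$ can be written as $\xi=d\eta+H[\xi]$, and $\Hm^k\cong H^k(V,\C)$,
\item[(ii)] $\Hm^k=\bigoplus_{p+q=k}\Hm^{p,q}$, and multiplication by $\omega^j$ maps $\Hm^{n-j}$ isomorphically onto $\Hm^{n+j}$.
\end{itemize}
\end{Hthm}

Henkin and Polyakov \cite{HP} sought a version of this theorem that can be used on singular varieties. For the $\db$-cohomology of bidegree $(0,q)$ on projective complete intersections they replaced $H$ by an explicit residual operator (see \cite{An} for related formulas on general varieties). Here we keep the harmonic projection and treat all bidegrees. There are two obstacles.

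The first is that a metric on the regular part of $V$ is usually incomplete, so that even integration by parts is in doubt. Cheeger, Goresky and MacPherson \cite{CGM} conjectured that the $L^2$ cohomology of the Fubini-Study metric is the intersection cohomology $IH^*(V)$. This is known for conical singularities \cite{Ch} and for isolated singularities \cite{Oh1}. An argument for the general case was proposed in \cite{Oh2}, but the later literature treats that case as open, as it does the $L^2$ Stokes formula (see \cite{PS, GL}).

The second is that canonical metrics, such as the singular K\"ahler-Einstein metrics of \cite{EGZ}, come with an estimate of the potential but in general with no asymptotic model. The known Hodge theorems for metrics of Poincar\'e type \cite{Zu, CKS, KK}, for Saper's metrics \cite{Sa}, and for locally symmetric metrics \cite{Lo, SS} all rest on such models.

Theorem~\ref{Main} below removes both obstacles. It assumes nothing about the singularities of $V$, about curvature or completeness, or about the gradient of the potential. To our knowledge it is new already for smooth $V$. We first fix the definitions.

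Let $V$ be a compact reduced complex space of pure dimension $n\geq1$ with a K\"ahler form $\omega_0$, that is, a form locally induced by a K\"ahler form of an ambient manifold. Let $\Sigma$ be a nowhere dense analytic subset containing the singular points, and let $U=V\setminus\Sigma$. We fix a {\it weight}, by which we mean any function $t\in C^\infty(U)$ with
\begin{equation}\label{Weight}
t\geq3,\qquad t\to+\infty\ \text{at}\ \Sigma,\qquad \ddb t\leq C\omega_0 .
\end{equation}
If $V\subset\C\P^N$ and $\Sigma$ is cut out by homogeneous polynomials $P_k$, one can take
$$t=\text{const}-\log\sum_k|P_k(z)|^2/|z|^{2\deg P_k},$$
which is comparable to $|\log\operatorname{dist}(z,\Sigma)|$ near $\Sigma$. On a compact K\"ahler manifold a weight is obtained by gluing such functions.

We call a smooth K\"ahler metric $\omega$ on $U$ {\it admissible} if $\omega\geq c\,\omega_0$ for some $c>0$. Its {\it harmonic forms} are the elements of
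$$\Hm^k(\omega)=\left\{\alpha\in L^2(U,\omega):\ \deg\alpha=k,\ d\alpha=0,\ d^*\alpha=0\right\},$$
where $d^*$ is the formal adjoint of $d$, and no boundary condition is imposed. We denote by $\Hm^{p,q}(\omega)$ the harmonic forms of bidegree $(p,q)$, and by $H$ the orthogonal projection onto $\Hm(\omega)=\bigoplus\Hm^k(\omega)$.

\begin{theorem}\label{Main}
Let $\omega=\omega_0+\ddb\varphi$ be an admissible metric on $U$, such that for some $C$ and $N$
\begin{equation}\label{Growth}
|\varphi|\leq C(\log t)^N .
\end{equation}
Then
\begin{itemize}
\item[(i)] every closed form $\xi\in L^2(U,\omega)$ satisfies
\begin{equation}\label{Decomposition}
\xi=\lim_{j\to\infty}d\eta_j+H[\xi]\quad\text{in}\ L^2(U,\omega)
\end{equation}
with smooth forms $\eta_j$ compactly supported in $U$, and $\xi$ is a limit of such differentials iff $H[\xi]=0$,
\item[(ii)] $\Hm^k(\omega)=\bigoplus_{p+q=k}\Hm^{p,q}(\omega)$, and multiplication by $\omega^j$ maps $\Hm^{n-j}(\omega)$ isomorphically onto $\Hm^{n+j}(\omega)$,
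\item[(iii)] there are isomorphisms
$$\Hm^k(\omega)\cong\Hm^k(\omega_0)\cong IH^k(V,\C),$$
the first of which is isometric, preserves bidegrees, and carries multiplication by $\omega$ to multiplication by $\omega_0$.
\end{itemize}
\end{theorem}

If $V$ is smooth and $\varphi$ is bounded above, then $\omega$ has finite volume, the smooth forms on $V$ are square integrable, and $H$ induces a map $H^{p,q}(V)\to\Hm^{p,q}(\omega)$. In a range of bidegrees we can then replace \eqref{Growth} by the full mass condition of Guedj and Zeriahi \cite{GZ}.

\begin{theorem}\label{Mass}
Let $V$ be a connected compact K\"ahler manifold, and let $\omega=\omega_0+\ddb\varphi$ be an admissible metric on $U$ with $\varphi$ bounded above. Then
\begin{itemize}
\item[(i)] the map $H^*(V,\C)\to\Hm(\omega)$ carries multiplication by $[\omega_0]$ to multiplication by $\omega$ iff
\begin{equation}\label{FullMass}
\int_U\omega^n=\int_V\omega_0^n ,
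\end{equation}
\item[(ii)] under condition \eqref{FullMass} the map $H^{p,q}(V)\to\Hm^{p,q}(\omega)$ is an isomorphism whenever $\min(p,q)\leq1$ or $\max(p,q)\geq n-1$, and therefore in all bidegrees if $n\leq3$.
\end{itemize}
\end{theorem}

{\bf Remark 1.} The singular K\"ahler-Einstein metrics of projective klt pairs have bounded potentials \cite{EGZ} and are admissible \cite{CC}, so Theorem~\ref{Main} applies to them. It also applies to metrics of Poincar\'e type. The case $\varphi=0$ is the conjecture of \cite{CGM}. We need it as the starting point and prove it in Section~\ref{Induced}.

{\bf Remark 2.} Condition \eqref{Growth} cannot be relaxed to $|\varphi|\leq Ct$. A K\"ahler metric on the blow-up of a manifold at a point has a potential of this size, and it has an extra harmonic form. The limit in \eqref{Decomposition} cannot be omitted either. If $\varphi=-(\log t)^2$ near a point of a curve, with $t=-\log|z|$, then cutoff functions supported in $\{J<\log t<J+1\}$ have Rayleigh quotients $O(1/J)$, and the range of $d$ is not closed. So Theorem~\ref{Main} cannot be proved by identifying the $L^2$ complex of $\omega$ with the intersection complex. We use instead the estimate of Lemma~\ref{Variation}: changing the potential by $\sigma$ changes the harmonic forms on a set $K$ by at most a constant times $\sup|\sigma|/\operatorname{dist}(\cdot,K)^2$.

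{\bf Remark 3.} Several tools are borrowed. Approximation by complete K\"ahler metrics was used in this subject by Ohsawa \cite{Oh1}. The twisted K\"ahler identities and the scaling of the Higgs field in Section~\ref{Stokes} are due to Simpson \cite{Si}. The spectral gap in Lemma~\ref{Gap} is the argument of Donnelly-Fefferman \cite{DF} and Gromov \cite{Gro}. Complete metrics with bounded potentials go back to Grauert \cite{Gra}.

{\bf Remark 4.} We have not determined whether \eqref{FullMass} suffices in the remaining bidegrees, the first of which is $(2,2)$ for $n=4$, or on singular $V$. Also, unlike the operators of \cite{HP}, the projection $H$ is not given by an explicit kernel.

\section{Stokes formula for admissible metrics.}\label{Stokes}

In this section we justify integration by parts and the K\"ahler identities for all admissible metrics. A {\it test form} is a smooth form with compact support. We denote by $\Dom d$ the space of $u\in L^2$ with $du\in L^2$, and by $\Dom_0d$ the closure of the test forms in its graph norm. The same notation is used for $d^*$.

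A K\"ahler metric has the {\it Stokes property} if $\Dom d=\Dom_0d$. In this case $\int d(a\wedge b)=0$ for $a,b\in\Dom d$, the operator $D=d+d^*$ is self-adjoint on $\Dom d\cap\Dom d^*$, and the kernel of $\Delta=D^2$ is the space of harmonic forms. We say that the metric is {\it regular} if, in addition, $(1+\Delta)^{-1}$ commutes with $L=\omega\wedge$, with its adjoint $\Lambda$, and with the projections onto bidegrees. Complete K\"ahler metrics are regular, because $D$ and its powers are essentially self-adjoint on test forms \cite{Cf}.

\begin{lemma}\label{Criterion}
Let $(M,\omega)$ be a K\"ahler manifold of dimension $n$, and let $f$ be a holomorphic function on $M$ with $0<|f|\leq1$ and $|df|_\omega\leq C$. If $\omega+i\theta\wedge\bar\theta$ is complete, where $\theta=df/f$, then $\omega$ is regular.
\end{lemma}
\begin{proof}
Put $h=\log|f|^2\leq0$ and $\omega_\lambda=\omega+\lambda i\theta\wedge\bar\theta$ for $0<\lambda\leq1$. We identify $L^2(\omega_\lambda)$ with $L^2(\omega)$ by the positive pointwise isometry, which preserves bidegrees and tends to the identity in $C^\infty_{\rm loc}$ as $\lambda\to0$. For $s>0$ consider
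$$d_s=d+s\,dh\wedge,\qquad T_s=\sqrt2\,(\db+s\,\theta\wedge),$$
with adjoints taken for $\omega_\lambda$. The K\"ahler identities for the trivial line bundle with Higgs field $s\theta$ (\cite{Si}, \S\S1--2) state that
$$\Delta_s=d_sd_s^*+d_s^*d_s=T_sT_s^*+T_s^*T_s ,$$
and that $\Delta_s$ commutes with the operators $L,\Lambda$ of $\omega_\lambda$. Since $\omega_\lambda$ is complete, $\Delta_s$ is essentially self-adjoint. Hence $R_{s,\lambda}=(1+\Delta_s)^{-1}$ commutes with $L,\Lambda$, and on test forms with $d_s,d_s^*,T_s,T_s^*$. We let $\lambda\to0$ along a fixed ultrafilter, and denote the weak limit of $R_{s,\lambda}$ by $R_s$.

{\it Step 1: $R_s$ is analytic in $s$.} Let $P$ multiply the $(p,q)$-forms by $p$. Then
\begin{equation}\label{Scaling}
T_s=s^PT_1s^{-P}.
\end{equation}
Therefore $(1+T_s^*T_s)^{-1}g=s^Px$, where $x\in\Dom T_1$ solves
$$\langle s^{2P}x,y\rangle+\langle s^{2P}T_1x,T_1y\rangle=\langle s^Pg,y\rangle\quad\text{for all}\ y\in\Dom T_1.$$
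For complex $s$ with $|\arg s|<\pi/4n$ the left-hand side is coercive, with constants depending only on $s$ and $n$. By the Lax-Milgram lemma $(1+T_s^*T_s)^{-1}$ extends holomorphically to this sector, with local bounds independent of $\lambda$. The same holds for $(1+T_sT_s^*)^{-1}$, since $T_s^*=s^{-P}T_1^*s^P$. As $T_s^2=0$, we have
$$R_{s,\lambda}=(1+T_s^*T_s)^{-1}+(1+T_sT_s^*)^{-1}-1,$$
and by Montel's theorem $R_s$ extends holomorphically to the sector.

{\it Step 2: $u_s=e^{sh}R_sg\in\Dom_0d$ for every test form $g$ and every $s>0$.} We have $du_s=e^{sh}R_sd_sg$, so $u_s$ is a holomorphic function of $s$ with values in $\Dom d$. For real $s\geq1/2$ the function $e^{sh}|dh|$ is bounded. Therefore $\chi(h/j)u_s\to u_s$ in $\Dom d$ as $j\to\infty$, where $\chi$ is a test function equal to $1$ near $0$. On the support of $\chi(h/j)$ the metric $\omega$ is equivalent to the complete metric $\omega_1$, and so $\chi(h/j)u_s\in\Dom_0d$. Thus the image of $u_s$ in $\Dom d/\Dom_0d$ vanishes for $s\geq1/2$, and by analyticity for all $s$.

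{\it Step 3: the limit $s\to0$.} Let $R$ be a weak limit point of $R_s$ as $s\to+0$. For a test form $g$ we obtain
\begin{equation}\label{Limit}
Rg\in\Dom_0d,\quad dRg=Rdg,\quad d^*Rg=Rd^*g,\quad g=Rg+dRd^*g+d^*Rdg .
\end{equation}
Since also $Rd^*g\in\Dom_0d$, it follows that for all $y\in\Dom_0d\cap\Dom d^*$
\begin{equation}\label{Weak}
\langle g,y\rangle=\langle Rg,y\rangle+\langle dRg,dy\rangle+\langle d^*Rg,d^*y\rangle .
\end{equation}
This determines $Rg$, so $R_s\to R$ weakly. Now compare \eqref{Weak} for $y=Rg$ with
$$\langle g,R_{s,\lambda}g\rangle=\|R_{s,\lambda}g\|^2+\|R_{s,\lambda}d_sg\|^2+\|R_{s,\lambda}d_s^*g\|^2 .$$
No norm is lost in the weak limit, and therefore $\lim_{s}\lim_\lambda\|R_{s,\lambda}g-Rg\|=0$.

{\it Step 4: $R$ preserves bidegrees.} The orthogonal projection onto the graph of $T=T_s$ is given on pairs of test forms by
$$\Pi_{s,\lambda}=R_{s,\lambda}\begin{pmatrix}1+TT^*&T^*\\ T&TT^*\end{pmatrix}.$$
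By Step 3 it converges strongly, in the same iterated sense, to an orthogonal projection $\Pi$. By \eqref{Scaling} we have $\Pi_{2s,\lambda}2^P\Pi_{s,\lambda}=2^P\Pi_{s,\lambda}$, hence $\Pi2^P\Pi=2^P\Pi$. Taking adjoints, we see that $\Pi$ commutes with $2^P$. So does $R$, which is the difference of the diagonal entries of $\Pi$.

Thus $R$ preserves bidegrees and commutes with $L$ and $\Lambda$. By Weil's formula for the Hodge star in terms of the Lefschetz decomposition, $R$ commutes with the star, and \eqref{Limit} gives $Rg\in\Dom_0d^*$. Let $u\in\Dom d$ be orthogonal to $\Dom_0d$ in the graph norm. Then $u=-d^*du$, so $d^*u=0$, and by \eqref{Limit}
$$\langle u,g\rangle=\langle u,Rg\rangle+\langle d^*u,Rd^*g\rangle+\langle du,dRg\rangle=0$$
for all test forms $g$. This proves the Stokes property, and \eqref{Weak} shows that $R=(1+\Delta)^{-1}$.
\end{proof}

\begin{proposition}\label{Regular}
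Every admissible metric $\omega$ on $U$ is regular.
\end{proposition}
\begin{proof}
Embed a neighborhood of a point of $V$ in $\C^N$, and let $B=V\cap\{|z|<a\}$ be a small ball. Choose $f$ holomorphic near $\bar B$, with $|f|\leq1$, whose zero set contains $\Sigma$ and is nowhere dense in $B$. Lemma~\ref{Criterion} applies to $B\setminus\{f=0\}$ with the metric $\omega-\ddb\log(a^2-|z|^2)$, which is equivalent to $\omega$ on smaller balls. Smooth functions on $V$ have $\omega$-bounded differentials, so a partition of unity gives the Stokes property for $\omega$.

For small $\epsilon>0$ the metrics $\omega-\epsilon\,\ddb\log t$ are complete by \eqref{Weight}. Apply their resolvents to a test form $g$, and let $x$ be a weak limit point as $\epsilon\to0$. Then $x,dx,d^*x,dd^*x,d^*dx$ are in $L^2(\omega)$ and $(1+\Delta)x=g$, so $x=(1+\Delta)^{-1}g$ by the Stokes property. The commutation relations pass to this weak limit.
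\end{proof}

The first half of this proof also shows that $\Dom d$ does not change, globally or locally, when $\Sigma$ is enlarged.

We shall use regularity in the following form. The operators $L,\Lambda$ and the bidegree projections preserve the domains of all powers of $D$, and they are bounded for the seminorms $\|D^ju\|$. If $u$ has pure bidegree, then $\partial u,\db u,\partial^*u,\db^*u$ are the bidegree components of $Du$. In particular all four vanish if $u$ is harmonic, and all four are orthogonal to the harmonic forms if $u\in\Dom D$.

\section{Harmonic forms of the induced metric.}\label{Induced}

In this section we compute $\Hm(\omega_0)$. Let $\Ls$ be the complex of sheaves on $V$ whose sections over $W$ are the forms $u$ on $W\cap U$, such that $u$ and $du$ are in $L^2(\omega_0)$ near every point of $W$. These sheaves are fine and do not depend on $\Sigma$. They are defined on noncompact spaces as well.

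We work near a point $x=0\in V\subset\C^N$, and put $r=|z|$. We may assume that $\omega_0$ is Euclidean and that $\Sigma=\{f=0\}\ni x$. We use two results of Lipschitz geometry.
\begin{itemize}
\item[(M)] (\cite{Mo}, see also \cite{Pa}.) Near $x$ the pair $(V,\Sigma)$ has a complex analytic stratification which is locally bi-Lipschitz trivial along the strata.
\item[(V)] (\cite{Va}, Theorem 3.4.1, applied to $U\cup\{x\}$.) For small $\epsilon$ there is a subanalytic homeomorphism of $U\cap\{r\leq\epsilon\}$ onto $(0,\epsilon]\times K$, where $K=U\cap\{r=\epsilon\}$, which has first component $r$ and is bi-Lipschitz on every set $\{r\geq\delta\}$.
\end{itemize}
The best bi-Lipschitz constant in (V) is a globally subanalytic function of $\delta$, and is therefore $O(\delta^{-\nu})$ for some $\nu$. We take $\epsilon$ so small that $r$ has no critical points on $U\cap\{r\leq\epsilon\}$, and we call the curves $(0,\epsilon]\times\{\text{point}\}$ rays.

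For $0<a<\epsilon$ put $B=V\cap\{r<a\}$ and $B'=V\cap\{r<\epsilon\}$, and consider on $U\cap B$ the metrics
$$\gamma_m=-\ddb\log(a^{2m}-r^{2m}),\qquad m=1,2,\dots$$
On smaller balls $\gamma_m$ is equivalent to $r^{2m-2}\omega_0$, so there the squared $\gamma_m$-norm of a $k$-form is equivalent to
\begin{equation}\label{Conformal}
\int r^{(2m-2)(n-k)}|u|^2_{\omega_0}\,\omega_0^n .
\end{equation}
Lemma~\ref{Criterion}, applied with $f^m$, shows that every $\gamma_m$ is regular.

\begin{lemma}\label{Gap}
For the metric $\gamma_1$ the operator $d$ has closed range, and every closed $L^2$ form of degree $k\neq n$ has an $L^2$ primitive. If $k>n$, then the $k$-forms in $L^2(U\cap B,\omega_0)$ belong to $L^2(\gamma_1)$. If $k<n$, then with $\varrho=a^2-r^2$
\begin{equation}\label{Boundary}
\int_{U\cap B}\left(|u|^2_{\omega_0}+\varrho^{-1}|d\varrho\wedge u|^2_{\omega_0}\right)\omega_0^n\leq C\|u\|^2_{\gamma_1}.
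\end{equation}
\end{lemma}
\begin{proof}
We have $\gamma_1=d\eta$ with $\eta=-i\db\log\varrho$ bounded for $\gamma_1$. Hence $\langle Lv,w\rangle=\langle\eta\wedge v,d^*w\rangle+\langle\eta\wedge dv,w\rangle$ for $v,w\in\Dom D$. For a $k$-form $u\in\Dom D$ regularity then gives
$$|k-n|\,\|u\|^2=|\langle L\Lambda u,u\rangle-\langle Lu,Lu\rangle|\leq C\|u\|\,\|Du\| ,$$
which implies the first assertion.

The eigenvalues of $\gamma_1$ with respect to $\omega_0$ are $\varrho^{-1}$, taken $n-1$ times, and a number $\mu\in[\varrho^{-1},C\varrho^{-2}]$ in the direction of $\partial\varrho$. Components of a $k$-form with none, one or two factors in that direction receive the weights
$$\mu\varrho^{k-n+1},\qquad\varrho^{k-n},\qquad\mu^{-1}\varrho^{k-n-1}.$$
For $k>n$ all three are bounded. For $k<n$ the third is bounded below and the first two are at least $c\varrho^{-1}$. The components of the third kind do not contribute to $d\varrho\wedge u$, and \eqref{Boundary} follows.
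\end{proof}

In the next lemma the metrics $\gamma_m$ with large $m$ give access to the middle degree.

\begin{lemma}\label{Compact}
If $\xi\in\Gamma_c(B,\Ls^k)$ is closed and $k\leq n$, then $\xi=du$ with $u\in\Gamma_c(B',\Ls^{k-1})$.
\end{lemma}
\begin{proof}
We first find a primitive in $L^2(\gamma_1)$. For $k<n$ it is given by Lemma~\ref{Gap}. For $k=n$ we integrate $\xi$ along the rays, starting from $r=\epsilon$. We obtain a primitive $u_0$ that vanishes near $r=a$, and $r^{m-1}u_0\in L^2(\omega_0)$ for large $m$, by the polynomial bound in (V). By \eqref{Conformal}, $u_0\in\Dom d$ for $\gamma_m$. The Stokes property shows that $\xi$ is a limit in $L^2(\gamma_m)$ of differentials of test forms, which we may take supported in a fixed smaller ball. For $n$-forms the norm \eqref{Conformal} does not depend on $m$. So $\xi$ is in the closure of the range of $d$ for $\gamma_1$, and this range is closed.

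Extend the primitive $u\in L^2(\gamma_1)$ by zero. It is in $L^2(\omega_0)$ by \eqref{Boundary}. Let $\chi$ vanish near $0$ and equal $1$ on $[1,\infty)$. On a compact subset of $U$ the shell $\{0<\varrho<\delta\}$ has volume $O(\delta)$. Hence \eqref{Boundary} and the Cauchy-Schwarz inequality give $d\chi(\varrho/\delta)\wedge u\to0$ in $L^1_{\rm loc}(U\cap B')$ as $\delta\to0$, and $du=\xi$ on $U\cap B'$.
\end{proof}

\begin{proposition}\label{CGM}
The complex $\Ls$ is quasi-isomorphic to the intersection complex of $V$. Consequently $\Hm^k(\omega_0)\cong IH^k(V,\C)$ for compact $V$.
\end{proposition}
\begin{proof}
The intersection complex is characterized by local axioms and is a topological invariant \cite{GM}. We argue locally, by induction on $n$, the case $n=0$ being trivial. A point $y\neq x$ near $x$ lies on a stratum of positive dimension. By (M) it has a neighborhood which is bi-Lipschitz equivalent, as a stratified set, to the product of a ball and an analytic set of smaller dimension. The complex $\Ls$ is a bi-Lipschitz invariant, and its local cohomology is unchanged by taking a product with a ball (the $L^2$ Poincar\'e lemma, see \cite{Ch}). So the assertion holds on a punctured neighborhood of $x$. By Deligne's construction \cite{GM} it remains to prove
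\begin{equation}\label{Axioms}
H^k_{\{x\}}(\Ls)=0\ \ \text{for}\ k\leq n,\qquad H^k(\Ls_x)=0\ \ \text{for}\ k\geq n .
\end{equation}

The sections of $\Ls$ over a punctured ball that vanish near its boundary sphere form an acyclic complex, by integration along the rays. Hence the natural maps $H^k_{\{x\}}(\Ls)\to H^k_c(B,\Ls)\to H^k_c(B',\Ls)$ are isomorphisms. For $k\leq n$ the second map is zero by Lemma~\ref{Compact}. This proves the first equality in \eqref{Axioms}.

Let $\xi$ be a closed germ of degree $k\geq n$. Decreasing $a$, we assume it defined near $\bar B$. If $k>n$, it is exact by Lemma~\ref{Gap}. If $k=n$, take a function $\chi(r)$ with compact support in $B$, equal to $1$ near $x$, and put $w=d(\chi\xi)$. By the Stokes property, $w$ is a limit in $L^2(\gamma_m)$ of differentials of test forms supported in a fixed smaller ball. For large $m$, integration $\pi_*$ over the whole rays maps such $(n+1)$-forms continuously into $L^2(K)$, by \eqref{Conformal} and (V). So $\pi_*w$ is a limit of exact forms in $L^2(K)$.

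The $L^2$ cohomology of $K$ is the cohomology of $\Ls$ on the punctured ball, and so is finite-dimensional. Hence $d$ has closed range on $K$, and $\pi_*w$ is exact. By the Poincar\'e lemma with compact supports in $r$, we have $w=dw'$ with $w'\in\Gamma_c(B\setminus\{x\},\Ls^n)$. The form $\chi\xi-w'$ is closed and equals $\xi$ near $x$, and it is exact by Lemma~\ref{Compact}. This proves \eqref{Axioms}.

For compact $V$ the $L^2$ cohomology is therefore $IH^*(V,\C)$. Since it is finite-dimensional, $d$ has closed range, and the cohomology is represented by harmonic forms.
\end{proof}

\section{Estimates for the variation of harmonic forms.}\label{Estimates}

In this section we compare the harmonic forms of two admissible metrics. We begin with perturbations supported on a compact set. The estimate involves no derivative of the perturbation, and its constant depends only on the dimension.

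\begin{lemma}\label{Variation}
Let $\omega$ and $\omega'=\omega+\ddb\sigma$ be admissible, with $\sigma$ constant outside a compact subset of $U$. Then
\begin{itemize}
\item[(i)] the harmonic projection $A:\Hm(\omega)\to\Hm(\omega')$ is an isometric isomorphism, which preserves bidegrees and intertwines the operators $L$,
\item[(ii)] if $\rho\geq0$ vanishes on an open set $K$, $|d\rho|\leq1$ for both metrics, and $|\sigma|\leq\epsilon\rho^2$, then
\begin{equation}\label{Key}
\|A\alpha-\alpha\|_{L^2(K)}\leq C_n\,\epsilon\,\|\alpha\| .
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The metrics $\omega_\tau=\omega+\tau\,\ddb\sigma$, $0\leq\tau\leq1$, are regular and mutually equivalent. They have the same closed $L^2$ forms and the same closure $\mathcal B$ of the range of $d$, so $A$ is an isomorphism. It preserves bidegrees by regularity. It intertwines the operators $L$, because $\ddb\sigma\wedge\alpha=\ddb((\sigma-c)\alpha)$ for harmonic $\alpha$, where $c$ is the value of $\sigma$ near $\Sigma$.

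Let $\alpha_\tau$ be the $\omega_\tau$-harmonic form in $\alpha+\mathcal B$. From now on all operators and products refer to $\omega_\tau$. Diagonalizing $\ddb\sigma$ at a point, we find that the $\tau$-derivative of the scalar product is $\langle Y\cdot,\cdot\rangle$, where $Y=[\Lambda,\ddb\sigma\wedge]$. Differentiating the relation $\alpha_\tau\perp\mathcal B$, we obtain
\begin{equation}\label{Flow}
\dot\alpha_\tau=-QY\alpha_\tau,\qquad\frac{d}{d\tau}\|\alpha_\tau\|^2=\langle Y\alpha_\tau,\alpha_\tau\rangle ,
\end{equation}
where $Q$ is the orthogonal projection onto $\mathcal B$. Let $Z=-i\db^*\partial^*$ be the formal adjoint of $\ddb$. Since $\alpha_\tau$ and $\Lambda\alpha_\tau$ are harmonic, for $b\in\Dom\Delta$ we have
\begin{equation}\label{Parts}
\langle Y\alpha_\tau,b\rangle=\langle\sigma\alpha_\tau,ZLb\rangle-\langle\sigma\Lambda\alpha_\tau,Zb\rangle .
\end{equation}
Indeed, integration by parts gives this with $\sigma-c$ in place of $\sigma$, and the constant contributes nothing, because $Zb$ and $ZLb$ are orthogonal to the harmonic forms. For $b=\alpha_\tau$ the right-hand side of \eqref{Parts} vanishes, and (i) follows.

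In (ii) we may truncate $\rho$ and assume it bounded. If $u\in\Dom\Delta$ and $\Delta u$ is supported in $K$, then $\langle Du,D(\rho^{2j}u)\rangle=0$, and therefore
\begin{equation}\label{Caccioppoli}
\|\rho^jDu\|\leq2j\,\|\rho^{j-1}u\|,\qquad j=1,2 .
\end{equation}
Let $g$ be a test form in $K$, and let $b=Qg$. Then $\|b\|\leq\|g\|$, the form $b$ is in the domain of every power of $\Delta$, and $\Delta b=dd^*g$ is supported in $K$. We apply \eqref{Caccioppoli} with $j=1$ to each bidegree component $u$ of $b$ and of $Lb$, and then with $j=2$ to the component $\partial^*u$ of $Du$. This gives
$$\|\rho^2Zb\|+\|\rho^2ZLb\|\leq C_n\|g\| .$$
By \eqref{Flow} and \eqref{Parts}, $|\langle\dot\alpha_\tau,g\rangle|=|\langle Y\alpha_\tau,b\rangle|\leq C_n\epsilon\|\alpha\|\,\|g\|$. The metric on $K$ does not depend on $\tau$, and integration in $\tau$ gives \eqref{Key}.
\end{proof}

We now remove the condition on the support. Let us write $\omega'\sim\omega''$ if $\dim\Hm^{p,q}(\omega')=\dim\Hm^{p,q}(\omega'')\leq\infty$ for all $p,q$, and if, in case all these dimensions are finite, there is an isometry $\Hm(\omega')\to\Hm(\omega'')$ that preserves bidegrees and intertwines the operators $L$.

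\begin{lemma}\label{Quadratic}
Let $\omega'$ and $\omega''=\omega'+\ddb u$ be admissible. Let $\rho=\rho(t)>0$ be a smooth nondecreasing function of $t$, such that $\rho^2=O(t)$ and $d\rho$ is bounded for both metrics. If $u=o(\rho^2)$ as $t\to\infty$, then $\omega'\sim\omega''$.
\end{lemma}
\begin{proof}
Fix a finite-dimensional subspace $E\subset\Hm(\omega')$ and $\epsilon>0$. Choose an open set $K\Subset U$ with $\|\alpha\|_{L^2(K)}\geq(1-\epsilon)\|\alpha\|$ on $E$. Choose test functions $\kappa_0,\kappa$ with values in $[0,1]$, such that $\kappa_0=1$ on $K$ and $\kappa=1$ on $\supp\kappa_0$. The function $\tilde\rho=(1-\kappa_0)\rho$ satisfies $|d\tilde\rho|\leq C_K$ for both metrics.

For a small $\eta>0$ take $t_1$, such that $\supp\kappa\subset\{t<t_1\}$ and $|u|\leq\eta\rho^2$ for $t\geq t_1$. Put $e=\eta\rho(t_1)^2$. Let $M$ be a regularized maximum (\cite{De}, Lemma I.5.18), such that $\max\leq M\leq\max+e$, and such that an argument may be omitted when it is smaller than another one by $e$. For small $\delta>0$ and large $t_2$ define
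\begin{equation}\label{Sigma}
\sigma=\begin{cases}-\delta t&\text{for}\ t\leq t_1,\\
M\left(-\delta t,\ \ u-4e-e\,t/t_2,\ \ -7\eta\rho(t_2)^2\right)&\text{for}\ t\geq t_1.\end{cases}
\end{equation}
We require $\delta t_1\leq\eta\min\rho^2$. This function has the following properties.
\begin{itemize}
\item[(a)] It is smooth, since at $t=t_1$ the first argument exceeds the others by $2e$.
\item[(b)] It is constant near $\Sigma$, since $u=o(t)$ and the first two arguments tend to $-\infty$.
\item[(c)] For $t_1\leq t\leq t_2$ the second argument is at least $-6\eta\rho^2$, so there the third may be omitted. It also follows that $|\sigma|\leq7\eta\rho^2$ everywhere.
\item[(d)] At each point $\omega_\sigma=\omega'+\ddb\sigma$ dominates one half of a convex combination of $\omega'$ and $\omega''$. This follows from the convexity of $M$ and from \eqref{Weight}, once $\delta$ and $e/t_2$ are small. So $\omega_\sigma$ is admissible, and $|d\tilde\rho|\leq2C_K$ for $\omega_\sigma$.
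\end{itemize}

We pass from $\omega'$ to $\omega_\sigma$ in two steps. The perturbation $\sigma_1=-\delta\kappa t$ tends to zero in $C^2$ as $\delta\to0$, so it changes the harmonic forms arbitrarily little in norm. The remainder satisfies $|\sigma-\sigma_1|\leq7\eta\tilde\rho^2$, and \eqref{Key} applies to it with the function $\tilde\rho/2C_K$. Choosing first $\eta$ and then $\delta$ small, we obtain for all large $t_2$ isometries $A:\Hm(\omega')\to\Hm(\omega_\sigma)$ with
$$\|A\alpha\|_{L^2(K,\omega_\sigma)}\geq(1-2\epsilon)\|\alpha\|\quad\text{for}\ \alpha\in E .$$

Let $t_2\to\infty$. By (c), $\omega_\sigma$ converges in $C^\infty_{\rm loc}$ to an admissible metric $\omega^*$, whose potential relative to $\omega'$ equals $u-4e$ near $\Sigma$. Local weak limits of the forms $A\alpha$ along an ultrafilter are closed, coclosed and square integrable for $\omega^*$. They define a linear contraction $\Hm(\omega')\to\Hm(\omega^*)$ with the same lower bound on $E$. We compose it with the isometry $\Hm(\omega^*)\to\Hm(\omega'')$ of Lemma~\ref{Variation}.

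The result is a contraction $\Hm(\omega')\to\Hm(\omega'')$, which preserves bidegrees, intertwines the operators $L$, and is bounded below by $1-2\epsilon$ on $E$. Hence $\dim\Hm^{p,q}(\omega')\leq\dim\Hm^{p,q}(\omega'')$, and by symmetry the dimensions are equal. If they are finite, we take $E=\Hm(\omega')$. A limit point of the contractions as $\epsilon\to0$ is then the required isometry.
\end{proof}

For an incomplete metric there may be no unbounded function $\rho$ of this kind. In the next proposition we create one by repeated use of the lemma.

\begin{proposition}\label{Invariance}
If $\omega'$ and $\omega''=\omega'+\ddb u$ are admissible and $|u|\leq C(\log t)^N$, then $\omega'\sim\omega''$.
\end{proposition}
\begin{proof}
Put $\ell=\log t$, $a_j=j/2-1/4$ and $\beta_j=-\ell^{a_j}/a_j$ for $0\leq j\leq J$, where $a_J+1>N$. As functions of $t$,
$$\beta_j'=-\ell^{a_j-1}/t,\qquad\beta_j''=\left(\ell^{a_j-1}-(a_j-1)\ell^{a_j-2}\right)/t^2 .$$
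After adding a large constant to $t$, we obtain from \eqref{Weight}
$$\ddb\beta_j\geq-\epsilon\,\omega_0+\tfrac12\,\ell^{a_j-1}\,i\partial\ell\wedge\db\ell ,$$
with $\epsilon$ as small as we please. So the metrics $\omega'_j=\omega'+\ddb(\beta_0+\dots+\beta_j)$ are admissible, and $\rho_j=\ell^{(a_j+1)/2}$ has bounded differential for all $\omega'_k$ with $k\geq j$.

Since $\beta_0=4\ell^{-1/4}\to0$, Lemma~\ref{Quadratic} with $\rho=1$ gives $\omega'\sim\omega'_0$. Since $\beta_{j+1}=o(\rho_j^2)$, the same lemma gives $\omega'_j\sim\omega'_{j+1}$. Thus $\omega'\sim\omega'_J$, and in the same way $\omega''\sim\omega''_J$. Finally, $\omega''_J=\omega'_J+\ddb u$ with $u=o(\rho_J^2)$, so $\omega'_J\sim\omega''_J$.
\end{proof}

\section{Proof of Theorem~\ref{Main}.}\label{ProofMain}

By Proposition~\ref{Regular} the metric $\omega$ is regular. A closed $L^2$ form is harmonic exactly when it is orthogonal to the differentials of all test forms, which gives (i). The space $\Hm(\omega)=\ker\Delta$ is invariant under the bidegree projections and under $L$ and $\Lambda$. The inverse of the pointwise isomorphism $L^j$ on $(n-j)$-forms is a polynomial in $L$ and $\Lambda$, and (ii) follows.

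To prove (iii), we note that $\Hm^k(\omega_0)\cong IH^k(V,\C)$ by Proposition~\ref{CGM}, so this space is finite-dimensional. By \eqref{Growth} and Proposition~\ref{Invariance} we have $\omega_0\sim\omega$, which gives the required isometry. \qed

\section{Proof of Theorem~\ref{Mass}.}\label{ProofMass}

In this section $V$ is smooth. We may assume that $\varphi\leq0$. The functions $\varphi$ and $-t$ extend to quasi-plurisubharmonic functions on $V$. Put $\Phi=\varphi-\log t$, which tends to $-\infty$ at $\Sigma$, and fix $A$, such that
$$A\omega_0+\ddb\Phi\geq\omega,\qquad\ddb t\leq(A-1)\omega_0 .$$
For $T\geq1$ let $\chi=\chi_T$ be a smooth convex function with $\chi=0$ on $(-\infty,-T-1]$ and $\chi'=1$ on $[-T,\infty)$.

We start with (i). The numbers $I_j=\int_U\omega^j\wedge\omega_0^{n-j}$ satisfy $I_{j+1}\leq I_j$. Indeed, the integral of $\ddb\chi(\varphi-\delta t)\wedge\omega^j\wedge\omega_0^{n-j-1}$ is zero, so
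$$\int_U\chi'(\varphi-\delta t)\,\big(\omega-(1+A\delta)\omega_0\big)\wedge\omega^j\wedge\omega_0^{n-j-1}\leq0,$$
and we let $T\to\infty$ and then $\delta\to0$. In particular the volume is finite.

Assume \eqref{FullMass}, so that all $I_j$ are equal, and consider the harmonic form $e=\omega-H[\omega_0]$. The function $\Lambda e$ is constant, and $\int e\wedge\omega^{n-1}=I_n-I_{n-1}=0$. So $e$ is primitive, and it vanishes if $n=1$. For $n\geq2$ its squared norm is a multiple of $\int e^2\wedge\omega^{n-2}=I_n-2I_{n-1}+I_{n-2}=0$. Thus $\omega-\omega_0$ is a limit of exact forms, and so is its product with any closed smooth form on $V$. This is the compatibility asserted in (i). Conversely, if $H[\omega_0]=\omega$, then $\int(\omega-\omega_0)\wedge\omega^j\wedge\omega_0^{n-j-1}=0$ for all $j$, and \eqref{FullMass} holds.

We turn to (ii). By the Stokes property, a harmonic form is an integrable closed current on $V$, and $H[\xi]$ has the cohomology class of $\xi$ for closed smooth $\xi$. So the map in (ii) is injective, and we must show that a form $\alpha\in\Hm^{p,q}(\omega)$ with zero class vanishes.

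If $q=0$, then $\alpha$ is holomorphic and belongs to $L^2(\omega_0)$. It extends holomorphically to $V$, and so it is zero. By conjugation, by (i) and by the Lefschetz isomorphisms, only the case $q=1$, $1\leq p\leq n-1$ remains. In this case $\alpha$ is primitive. Indeed, $\zeta=\Lambda\alpha$ is a holomorphic form on $V$, and $\|\zeta\|^2$ is a multiple of
$$\int\alpha\wedge\bar\zeta\wedge\omega^{n-p}=\int\alpha\wedge\bar\zeta\wedge\omega_0^{n-p}=0 .$$

Let $G_0$ be the Green operator of the $\db$-Laplacian of $(V,\omega_0)$, and let $v=\db^*_{\omega_0}G_0\alpha$. This $(p,0)$-current is smooth on $U$, where
\begin{equation}\label{Primitive}
\db v=\alpha,\qquad\partial v=0,\qquad\partial^*v=i\Lambda\alpha=0 .
\end{equation}
Here and below, adjoints and norms without an index refer to $\omega$. The form $S_v=i^{p^2}v\wedge\bar v$ is positive, and $\ddb S_v$ is a constant multiple of $\alpha\wedge\bar\alpha$. Hence for every smooth function $F$ which is constant near $\Sigma$
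\begin{equation}\label{Jensen}
\Big|\int_U\ddb F\wedge S_v\wedge\omega_0^j\wedge\omega^{n-p-1-j}\Big|\leq C\sup|F|,\qquad0\leq j\leq n-p-1 .
\end{equation}
We first bound the growth of $v$.

\begin{lemma}\label{Energy}
For $T\geq1$ we have $\int_{\{\Phi>-T\}}|v|^2\omega^n\leq CT$.
\end{lemma}
\begin{proof}
Put $E_j=\int\chi'(\Phi)\,S_v\wedge\omega_0^j\wedge\omega^{n-p-j}$. Since $\ddb\chi(\Phi)\geq\chi'(\Phi)(\omega-A\omega_0)$, inequality \eqref{Jensen} gives $E_j\leq AE_{j+1}+CT$. So it suffices to prove that $E=E_{n-p}\leq CT$.

The $(p,1)$-form $u=\db G_0(\chi'(\Phi)v)$ is smooth on $V$ and satisfies the Laplace equation of $\omega_0$ on $\{\Phi<-T-1\}$. Its Sobolev norm for $\omega_0$ satisfies $\|u\|_{W^{1,2}}^2\leq CE$, and $E$ is a constant multiple of $\langle\alpha,u\rangle_{\omega_0}$. Diagonalizing $\omega\geq c\,\omega_0$, we find that for $(p,1)$-forms $|\alpha|^2_{\omega_0}\omega_0^n\leq C(\operatorname{tr}_{\omega_0}\omega)\,|\alpha|^2\omega^n$. Therefore
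\begin{equation}\label{Duality}
E^2\leq C\int_U|u|^2_{\omega_0}\,\omega\wedge\omega_0^{n-1}\leq C\int_V|u|^2_{\omega_0}\,(A\omega_0+\ddb\Phi)\wedge\omega_0^{n-1}.
\end{equation}

Put $m=T+3$, and let $\Phi_T\geq\Phi$ be a regularized maximum of $\Phi$ and $-m$, equal to $\Phi$ on $\{\Phi\geq-T-2\}$. It is smooth on $V$. Where $\Phi_T\neq\Phi$, Bochner's formula gives $\ddb|u|^2_{\omega_0}\wedge\omega_0^{n-1}\geq-C|u|^2_{\omega_0}\omega_0^n$. So the contribution of $\Phi-\Phi_T$ to the last integral in \eqref{Duality} is at most
$$C\int_V|\Phi|\,|u|^2_{\omega_0}\omega_0^n\leq C\|u\|^2_{W^{1,2}},$$
by the Sobolev inequality, since $\Phi$ lies in every $L^s$ with $s<\infty$.

In the remaining integral the form $A\omega_0+\ddb\Phi_T$ is positive, so at the cost of a constant we may insert the factor $e^{\Phi_T/m}\in[e^{-1},1]$. With all operations taken for $\omega_0$, integration by parts gives
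\begin{multline*}
\int_Ve^{\Phi_T/m}|u|^2\operatorname{div}\nabla\Phi_T
=-\int_Ve^{\Phi_T/m}\Big(\frac1m|u|^2|\nabla\Phi_T|^2+\nabla|u|^2\cdot\nabla\Phi_T\Big)\\
\leq m\int_V|\nabla u|^2 .
\end{multline*}
Thus $E^2\leq CT\|u\|^2_{W^{1,2}}\leq CTE$.
\end{proof}

Next fix a test form $g$ of bidegree $(p,1)$ on $U$, and put
$$w=\lim_{\mu\to+0}2\,\partial^*\db^*(\mu+\Delta)^{-1}g,\qquad y=\lim_{\mu\to+0}2\,\partial\db^*(\mu+\Delta)^{-1}g .$$
By regularity $\|\partial^*\db^*x\|+\|\partial\db^*x\|\leq C\|\Delta x\|$, so these limits exist in the domain of every power of $\Delta$. They satisfy
\begin{equation}\label{Splitting}
\db^*g=\partial w+\partial^*y,\qquad\partial^*w=0,\qquad\Delta w=0\ \text{outside}\ \supp g .
\end{equation}
In the following lemma the full mass condition supplies cutoff functions adapted to $v$ and $w$.

\begin{lemma}\label{Cutoff}
For $0<\epsilon<1$ and all large $T$ there are test functions $\vartheta=\vartheta_T$ in $\{\Phi>-3T\}$, with $0\leq\vartheta\leq1$, such that the sets $\{\vartheta_T\neq1\}$ lie in sets decreasing to a set of measure zero as $T\to\infty$, and
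$$\|\partial\vartheta\wedge v\|^2\leq C,\qquad\|\partial\vartheta\wedge w\|^2\leq C\epsilon/T ,$$
with $C$ independent of $\epsilon$ and $T$.
\end{lemma}
\begin{proof}
By Lemma 4.3 of \cite{DDL}, if an $\omega_0$-plurisubharmonic function $\varphi$ has full mass, then for every $b>1$ the function $b\varphi$ has an $\omega_0$-plurisubharmonic minorant. Take $b=1/\epsilon$, normalize the supremum of the minorant to be $0$, and subtract $t$. We obtain an $A\omega_0$-plurisubharmonic function $\psi\leq-3$ with $\epsilon\psi\leq\Phi+C_\epsilon$, whose $L^1$ norm is bounded independently of $\epsilon$.

By \cite{BK}, $\psi$ is a decreasing limit of smooth $A\omega_0$-plurisubharmonic functions. So for $T>C_\epsilon$ there is such a function $\psi_T$ with $\psi\leq\psi_T\leq0$, and with $\epsilon\psi_T\leq-2T$ on the compact set $\{\Phi\leq-3T\}\cup\Sigma$.

Fix a smooth function $\vartheta_0$ with values in $[0,1]$, equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-3/2]$. Fix a smooth convex function $X$, constant on $(-\infty,-2]$, with $X(x)=x$ near $0$ and $X''\geq c\,(\vartheta_0')^2$. Put
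$$\vartheta=\vartheta_0(\epsilon\psi_T/T),\qquad F=T\,X(\epsilon\psi_T/T).$$
Then $\{\vartheta\neq1\}\subset\{\epsilon\psi<-T\}$, and $\max(\epsilon\psi,-2T)\leq F\leq0$. The function $F$ is constant on $\{\Phi\leq-3T\}$, and
\begin{equation}\label{Convex}
cT\,i\partial\vartheta\wedge\db\vartheta\leq\ddb F+A\epsilon\,\omega_0 .
\end{equation}
We multiply \eqref{Convex} by $S_v\wedge\omega^{n-p-1}$ and integrate over $\{\Phi>-3T\}$. Then \eqref{Jensen} and Lemma~\ref{Energy} give the first estimate.

For the second, put $S_w=i^{(p-1)^2}w\wedge\bar w$ and $\nu=\ddb S_w\wedge\omega^{n-p}$. Outside $\supp g$ the forms $\db w$ and $\partial\db w$ are primitive, by \eqref{Splitting} and the K\"ahler identities. There the pointwise Hodge-Riemann relations give
$$\nu=i^{p^2}\big(\partial w\wedge\overline{\partial w}-\db w\wedge\overline{\db w}\big)\wedge\omega^{n-p}\geq0 .$$
On $\supp g$ the form $\nu$ is bounded, and $\int_U\nu=0$ by the Stokes property. Hence
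$$\int_U\ddb F\wedge S_w\wedge\omega^{n-p}=\int_UF\nu\leq C\epsilon\|\psi\|_{L^1},$$
and \eqref{Convex} gives $T\|\partial\vartheta\wedge w\|^2\leq C\epsilon\left(\|\psi\|_{L^1}+\|w\|^2\right)$.
\end{proof}

Combining \eqref{Primitive} and \eqref{Splitting}, we obtain
$$\langle\vartheta v,\db^*g\rangle=-\langle v,\partial\vartheta\wedge w\rangle+\langle\partial\vartheta\wedge v,y\rangle .$$
By Lemmas~\ref{Energy} and \ref{Cutoff}, the first term on the right is at most $C\sqrt\epsilon$ in absolute value. The second is at most $C\|y\|_{L^2(\{\vartheta\neq1\})}$, which tends to zero as $T\to\infty$. The left-hand side tends to $\langle v,\db^*g\rangle=\langle\alpha,g\rangle$. Since $\epsilon$ and $g$ are arbitrary, $\alpha=0$, and Theorem~\ref{Mass} is proved. \qed

\end{document}
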